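\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathbf{h}}

\title[Szemer\'edi's theorem along restricted digits]{Reasonable bounds in Szemer\'edi's theorem along restricted-digit $\IP$ sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
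Let $b\ge 2$ and $k,d\ge 1$. We show that every subset of $\{1,\dots,N\}$ with at least $CN/(\log\log N)^{c}$ elements contains a progression
$$x,\ x+y^d,\ \dots,\ x+ky^d$$
in which $y$ is a positive integer whose digits in base $b$ are all $0$ or $1$. The exponent $c>0$ depends only on $k$ and $d$. For $d=1$ this is a bound of Gowers type in the $\IP$ Szemer\'edi theorem of Furstenberg and Katznelson, for the $\IP$ generated by the powers of $b$. The proof controls averages along this $\IP$ by Gowers norms on blocks of digits (Theorem~\ref{control}), and uses a polynomial recurrence theorem for sparse integers that needs only polynomially many digits (Theorem~\ref{recurrence}).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and reasonable bounds}
Szemer\'edi \cite{Sz} proved that a set of integers of positive upper density contains arbitrarily long arithmetic progressions. A quantitative form of such a theorem is called \emph{reasonable} if the density that it requires is a negative power of some fixed iterate of $\log N$, or smaller. The first reasonable bound for all lengths is due to Gowers \cite{Go01}:

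\begin{thm}[Gowers]
For every $k$ there is $c>0$ such that a subset of $\{1,\dots,N\}$ with no progression $x,x+y,\dots,x+ky$, $y\ge1$, has $O_k(N/(\log\log N)^{c})$ elements.
\end{thm}

This was improved by Leng, Sah and Sawhney \cite{LSS2}, and a quasipolynomial bound appears in the recent preprint \cite{OAI}.

Ergodic theory has produced many extensions of Szemer\'edi's theorem, such as the polynomial theorem of Bergelson and Leibman \cite{BL}. The ergodic proofs give no bounds, and Gowers raised the problem of finding reasonable ones (see \cite[Problem 3.3]{Pe}). For differences that are perfect powers, this was done by Prendiville \cite{Pr}:

\begin{thm}[Prendiville]\label{prendiville}
For all $k,d$ there is $c>0$ such that a subset of $\{1,\dots,N\}$ with no progression $x,x+y^d,\dots,x+ky^d$, $y\ge1$, has $O_{k,d}(N/(\log\log N)^{c})$ elements.
\end{thm}

Altman and Sawhney \cite{AS} obtained a bound with one more logarithm when $y^d$ is replaced by a fixed polynomial vanishing at zero.

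\subsection{$\IP$ configurations and integers with restricted digits}
The $\IP$ generated by a sequence of positive integers consists of the finite sums of its terms with distinct indices. The following theorem is due to Furstenberg and Katznelson \cite{FK85} for $d=1$. For general $d$ it is a case of a theorem of Bergelson and McCutcheon \cite{BM}.

\begin{thm}[$\IP$ Szemer\'edi theorem]\label{ipsz}
Given $k,d\ge1$ and an $\IP$, every set of integers of positive upper density contains a progression $x,x+y^d,\dots,x+ky^d$ with $y$ a nonzero element of the $\IP$.
\end{thm}

The basic example of a thin $\IP$ is the one generated by $1,b,b^2,\dots$. We denote it by $\CC$. It consists of the integers whose digits in base $b$ are all $0$ or $1$, and it has about $N^{\log 2/\log b}$ elements up to $N$. For $b\ge3$ it never contains both $y$ and $2y$ with $y\neq0$, so one cannot reach a difference in $\CC$ by thinning out a longer progression.

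The qualitative theory of averages along $\CC$ has developed quickly. Kra and Shalom \cite{KS} studied linear averages along $\IP$s with rational spectrum, of which $\CC$ is the model example. Holikov and Shalom \cite{HS} treated rationally independent polynomials. Burgin, Fragkos, Lacey, Mena and Reguera \cite{BFLMR} showed that the linear Furstenberg averages along integer Cantor sets have positive lower limit.

Much less is known about bounds. For $d=1$, Theorem~\ref{ipsz} follows from the density Hales--Jewett theorem \cite{FK91}. For that theorem Polymath \cite{Po} gave bounds of Ackermann type, and Shelah \cite{Sh} recently gave a bound in the Grzegorczyk class $\mathcal E^5$. For lines of length three, Bhangale, Khot, Liu and Minzer \cite{BKLM2} proved a reasonable bound. It gives three-term progressions with difference in $\CC$ at density $(\log\log\log\log\log N)^{-c}$. Analogous questions in $\mathbb F_p^n$ are studied in \cite{BKLM1,CFP,BFKLS}. For $b\ge3$ we know of no reasonable bound in the literature for four or more terms. If also $d\ge2$, we know of no effective bound for three or more terms.

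\subsection{Main results}
We prove reasonable bounds along $\CC$ for every length, every power and every base. They have the shape of the two theorems above, so at that level of precision the restriction on the digits costs nothing.

\begin{thm}[Szemer\'edi's theorem with restricted digits]\label{main}
For all $k,d\ge1$ there is $C=C(k,d)$ with the following property. Let $b\ge2$, $0<\delta\le 1/2$ and
$$N\ge b^{\,b^{\delta^{-C}}}.$$
Then every $A\subseteq\{1,\dots,N\}$ with $|A|\ge\delta N$ contains a progression $x,x+y^d,\dots,x+ky^d$ in which $y$ is a positive integer whose digits in base $b$ are all $0$ or $1$.
\end{thm}

The case $b=2$ is Theorem~\ref{prendiville}. Other digit sets and other coefficients follow at once.

\begin{cor}\label{digitsets}
Let $\mathcal D$ be a set of base $b$ digits that contains $0$ and at least one other digit. Let $d\ge 1$, and let $a_1,\dots,a_k$ be nonzero integers. There are $c,C>0$ such that, for $N\ge3$, every $A\subseteq\{1,\dots,N\}$ with $|A|\ge CN/(\log\log N)^c$ contains $x,x+a_1y^d,\dots,x+a_ky^d$ for some $x$ and some $y\ge1$ with all digits in $\mathcal D$.
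\end{cor}

In dynamical terms, we bound both the first return time in $\CC$ and the size of the intersection.

\begin{cor}\label{dynamical}
For all $k,d\ge1$ there is $C$ with the following property. Let $(Y,\mathcal B,\mu,T)$ be a measure preserving system, let $0<\delta\le1/2$ and $\mu(A)\ge\delta$, and put $n=b^{\delta^{-C}}$. Then there is a nonzero $y\in\CC$ with at most $n$ digits such that
$$\mu\bigl(A\cap T^{-y^d}A\cap\dots\cap T^{-ky^d}A\bigr)\ge b^{-n}.$$
\end{cor}

Our starting point is the idea of Holikov and Shalom \cite{HS}, which builds on \cite{KS}. An average along an $\IP$ splits exactly into independent averages over disjoint sets of generators. Hence the PET induction of Bergelson and Leibman \cite{B87,Le} can be run inside the $\IP$, the degenerate shifts are negligible, and one is led to nilsystems. We make this finitary and combine it with a density increment. Three difficulties arise.

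First, PET gives box norms along several different thin sets. We turn them into a true Gowers norm on a block of consecutive digits by passing to nested blocks (Section~\ref{sec:control}). Second, the increment must take place on a progression of difference $q^d$, where $q$ multiplies all short elements of $\CC$ into $\CC$. The pigeonhole principle would find such a $q$ with exponentially many digits, and iterating this loss gives a tower. We find one with polynomially many digits (Sections~\ref{sec:tori} and~\ref{sec:nil}). Third, the block of digits depends on the function being tested, while an increment by a constant factor needs one model that works for all the relevant blocks. We obtain it by a convexity argument (Section~\ref{sec:models}).

The only deep input is the inverse theorem of Leng, Sah and Sawhney \cite{LSS1}. The use of small PET shifts and of progressions of difference $q^d$ follows Prendiville \cite{Pr}. Increments by a constant factor go back to Heath-Brown and Szemer\'edi, and were used in higher order by Green and Tao \cite{GT09} and in \cite{LSS2}. Other borrowed ideas are credited where they appear.

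\subsection{Open questions}
We do not obtain reasonable bounds for Theorem~\ref{ipsz} in full. Our argument uses the relation between consecutive generators of $\CC$, both in Lemma~\ref{digitlemma} and in Theorem~\ref{recurrence}.

\begin{question}
Is there a reasonable bound, independent of the $\IP$, on the number of generators needed in Theorem~\ref{ipsz} when $d=1$?
\end{question}

We also use the homogeneity of $y^d$ when we rescale a progression.

\begin{question}
Are there reasonable bounds for $x,x+p_1(y),\dots,x+p_k(y)$ with $y\in\CC$, for arbitrary integer polynomials $p_i$ vanishing at zero?
\end{question}

\section{Preliminaries}

Throughout, $k,d\ge1$ and $b\ge2$ are fixed. The constants $C_1,C_2,\dots$ are positive integers. They and the implied constants depend only on $k$ and $d$ unless we say otherwise, and never on $b$. We write $[M]=\{0,1,\dots,M-1\}$. For $\theta\in\R$, $\|\theta\|$ is the distance to the nearest integer, and on $\T^K=(\R/\Z)^K$ we take the maximum over the coordinates. Functions are real valued, and \emph{$1$-bounded} means bounded by $1$ in absolute value.

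\subsection{Progression-free sets and finite systems}
For a finite set $I$ of nonnegative integers, put
$$\CC_I=\Bigl\{\sum_{j\in I}\epsilon_jb^j:\epsilon_j\in\{0,1\}\Bigr\},\qquad \CC_n=\CC_{[n]},$$
and let $\nu_I$ be the uniform probability measure on $\CC_I$. If $I$ and $J$ are disjoint, then
\begin{equation}\label{split}
\nu_{I\cup J}=\nu_I*\nu_J .
\end{equation}

\begin{dfn}
A set $A\subseteq\Z$ is \emph{$n$-free} if it contains no progression $x,x+y^d,\dots,x+ky^d$ with $y\in\CC_n\setminus\{0\}$. Let $\alpha(n)$ be the supremum of the densities of periodic $n$-free sets.
\end{dfn}

Clearly $\alpha$ is nonincreasing.

\begin{lemma}\label{interval}
An $n$-free set $A$ has at most $\alpha(n)(M+b^{dn})$ elements in any interval $I$ of $M$ integers.
\end{lemma}
\begin{proof}
Consider $(A\cap I)+(M+b^{dn})\Z$. Points in different copies of $A\cap I$ are more than $b^{dn}$ apart, while $y^d<b^{dn}$ for $y\in\CC_n$. So this periodic set is $n$-free.
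\end{proof}

We identify a periodic set with a subset of a finite cyclic group $X$, on which $\Z$ acts by $T^hf(x)=f(x+h)$. Averages and $L^2$ norms on finite sets are taken with respect to the uniform probability measure. We write
$$\Lambda_I(f_0,\dots,f_k)=\E_{x\in X}\E_{y\in\CC_I}\prod_{i=0}^kf_i(x+iy^d),\qquad \Lambda_I(f)=\Lambda_I(f,\dots,f).$$

\subsection{Box seminorms and windows}
Let $\Phi$ be a function on a product of $s$ finite probability spaces. Let $u_1,\dots,u_s$ be $1$-bounded functions such that $u_j$ does not depend on the $j$th variable. Applying the Cauchy--Schwarz inequality $s$ times gives the standard box inequality
\begin{equation}\label{box}
\Bigl|\E_h\Phi(h)\prod_{j=1}^su_j(h)\Bigr|^{2^s}\le \E_{h^0,h^1}\prod_{\omega\in\{0,1\}^s}\Phi(h_1^{\omega_1},\dots,h_s^{\omega_s}).
\end{equation}
It is also standard that the $2^s$th root of the right side is a seminorm in $\Phi$.

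For a finitely supported probability measure $\mu$ on $\Z$, let $q\mu$ be its image under multiplication by $q$, and let $\widehat\mu(\theta)=\E_{h\sim\mu}e^{2\pi i h\theta}$.

\begin{dfn}
For $f\colon X\to\R$ and such measures $\mu_1,\dots,\mu_s$, define
$$\|f\|_{\mu_1,\dots,\mu_s}^{2^s}=\E_{x\in X}\E_{h_j^0,h_j^1\sim\mu_j}\prod_{\omega\in\{0,1\}^s}f(x+h_1^{\omega_1}+\dots+h_s^{\omega_s}).$$
\end{dfn}

This is a seminorm, and it is symmetric in the measures.

\begin{lemma}\label{boxfacts}
Let $f\colon X\to\R$ be $1$-bounded.
\begin{enumerate}[label=(\roman*)]
\item If $q_j\in\Z$, and $u_j(x,h_1,\dots,h_s)$ is $1$-bounded and does not depend on $h_j$, then
$$\Bigl|\E_x\E_{h_j\sim\mu_j}f\Bigl(x+\sum_jq_jh_j\Bigr)\prod_ju_j\Bigr|\le\|f\|_{q_1\mu_1,\dots,q_s\mu_s}.$$
\item We have $|\E f|\le\|f\|_{\mu_1,\dots,\mu_s}\le\|f\|_2^{1/2^s}$.
\item There is a positive measure $\sigma$ on $\T$ of mass at most $1$, depending only on $f$ and $\mu_2,\dots,\mu_s$, such that $\|f\|^{2^s}_{\mu_1,\dots,\mu_s}=\int|\widehat{\mu_1}|^2\,d\sigma$ for every $\mu_1$.
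\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply \eqref{box} for each $x$ and then H\"older's inequality. The lower bound in (ii) is a case of (i). For the upper bound, estimate all factors but one by $1$. For (iii), fix $h_j^0,h_j^1$ for $j\ge2$, and let $F(x)$ be the product of the $2^{s-1}$ corresponding translates of $f$. Then
$$\E_x\E_{h^0,h^1\sim\mu_1}F(x+h^0)F(x+h^1)=\sum_\theta|\widehat F(\theta)|^2|\widehat{\mu_1}(\theta)|^2,$$
and $\sum_\theta|\widehat F(\theta)|^2\le1$. Now average over the fixed variables.
\end{proof}

\begin{dfn}
A \emph{window} of length $L$ is a set $w=\{m,\dots,m+L-1\}$ of digit positions, where $m\ge0$. Let $\lambda_w$ be the uniform measure on $b^m[b^L]$. Given $s\ge2$ and an integer $Q\ge1$, which will be clear from the context, we write
$$\|f\|_w=\|f\|_{Q\lambda_w,\dots,Q\lambda_w}\qquad(s\text{ measures}).$$
\end{dfn}

Thus $\lambda_w$ allows all digits in the positions of $w$, and $\|f\|_w$ is a local Gowers norm. If $w'\subseteq w$, then $\lambda_{w'}$ is a convolution factor of $\lambda_w$. By Lemma~\ref{boxfacts}(iii), replacing one measure $Q\lambda_w$ by $Q\lambda_{w'}$ in a box seminorm cannot decrease it. In particular,
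\begin{equation}\label{monotone}
\|f\|_w\le\|f\|_{w'}\qquad\text{whenever }w'\subseteq w.
\end{equation}

\subsection{Nilmanifolds and the inverse theorem}
We follow the conventions of Green and Tao \cite[Sections 2 and 6]{GT12}. Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$ and a rational filtration $G=G_1\ge\dots\ge G_{t+1}=\{1\}$. An adapted Mal'cev basis $X_1,\dots,X_m$ gives coordinates
$$\psi\bigl(\exp(u_1X_1)\cdots\exp(u_mX_m)\bigr)=(u_1,\dots,u_m).$$
In these coordinates $\Gamma$ is $\Z^m$, and each $G_j$ is defined by the vanishing of an initial segment of the coordinates. A coordinate has \emph{level} $j$ if it vanishes on $G_{j+1}$ but not on $G_j$. We use three standard facts.
\begin{enumerate}[label=(N\arabic*)]
\item The polynomial sequences $\Z\to G$ form a group under pointwise multiplication.
\item A sequence is polynomial if and only if, for each $j$, its coordinates of level $j$ are real polynomials of degree at most $j$.
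\item The coordinates of level $j$ define a homomorphism on $G_j$ with kernel $G_{j+1}$.
\end{enumerate}
The metric $d_G$ is the largest right-invariant metric with $d_G(x,y)\le|\psi(xy^{-1})|_\infty$, and $G/\Gamma$ carries the quotient metric.

\begin{dfn}
A \emph{nilsequence of degree $t$ and complexity at most $\Omega$} is a sequence $\phi(n)=F(g(n)\Gamma)$ with the following properties. The sequence $g$ is polynomial, and $F$ is real, $1$-bounded and $1$-Lipschitz. Moreover $m\le\Omega$, and the structure constants of the basis are rationals of height at most $\Omega$.
\end{dfn}

\begin{lemma}\label{lipschitz}
In this situation, $d_G(\psi^{-1}(u),\psi^{-1}(u'))\le(2\Omega)^{4t}|u-u'|_\infty$ for $u,u'\in[-2,2]^m$.
\end{lemma}
\begin{proof}
Suppose first that $u$ and $u'$ differ only in the $i$th coordinate, by $\tau$. Then $\psi^{-1}(u)\psi^{-1}(u')^{-1}=\exp(\tau Y)$, where
$$Y=\exp(u_1\operatorname{ad}X_1)\cdots\exp(u_{i-1}\operatorname{ad}X_{i-1})X_i.$$
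Each $\operatorname{ad}X_j$ has norm at most $\Omega^2$ with respect to $|\cdot|_\infty$, and any product of $t$ of them vanishes. Hence $|Y|_\infty\le(4\Omega^3)^t$. By right invariance, $d_G(\exp(\tau Y),1)\le n|\psi(\exp(\tau Y/n))|_\infty$ for every $n$, and the right side tends to $|\tau||Y|_\infty$. In general, change the $m\le\Omega$ coordinates one at a time.
\end{proof}

For $f\colon[M]\to\R$, let $\tilde f$ be its extension by zero to $\Z/2^sM\Z$. The Gowers norm on the interval is $\|f\|_{U^s[M]}=\|\tilde f\|_{U^s}/\|\one_{[M]}\|_{U^s}$, where both norms on the right are taken in this cyclic group. In particular $\|\tilde f\|_{U^s}\le\|f\|_{U^s[M]}$.

The following is \cite[Theorem 1.2]{LSS1}, after dividing by the Lipschitz norm and taking a real or imaginary part with a suitable sign.

\begin{thm}[Inverse theorem]\label{inverse}
Let $s\ge2$ and $0<\varepsilon<1/2$. There is $1\le\Omega\le\exp((\log(2/\varepsilon))^{O_s(1)})$ with the following property. If $f\colon[M]\to\R$ is $1$-bounded and $\|f\|_{U^s[M]}\ge\varepsilon$, then $\E_{n\in[M]}f(n)\phi(n)\ge1/\Omega$ for some nilsequence $\phi$ of degree $s-1$ and complexity at most $\Omega$.
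\end{thm}

\section{Uniformity estimates for polynomial averages along $\IP$ sets}\label{sec:control}

The goal of this section is a finitary counterpart, for $\CC$, of the characteristic factor theorems of \cite{KS,HS}.

\begin{thm}[Control by a single window]\label{control}
There are $s\ge2$ and $C_1$ with the following property. For every $0<\eta\le1/2$ there are integers $\ell\ge0$ and $Q,R\ge1$ with
$$\ell,\ R,\ \log_2(4Q)\ \le\ b^{C_1/\eta}$$
for which the following holds. Let $L\ge b^{C_1/\eta}$ be an integer, and let $w$ be a window of length $RL$ disjoint from $[\ell]$. Let $f_0,\dots,f_k\colon X\to\R$ be $1$-bounded, with $|\Lambda_{[\ell]\cup w}(f_0,\dots,f_k)|\ge\eta$. Then for each $i$ there is a window $w'\subseteq w$ of length $L$ such that $\|f_i\|_{w'}\ge\eta^{C_1}$.
\end{thm}

\subsection{A lemma on digits}
Large Fourier coefficients of sets with restricted digits occur at frequencies whose expansion has few changes of digit (see, for example, \cite{Gr}). We need this familiar fact in the following form.

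\begin{lemma}\label{digitlemma}
Let $I$ be the intersection of a window $w$ with a residue class modulo $s$. Let $q\neq0$ divide $Q$, let $0<\rho<1$, and let $R_1,L$ be integers with
$$R_1\ge2b^{2s}\log(1/\rho),\qquad L\ge s,\qquad b^L\ge4Q.$$
Split a window $v\subseteq w$ of length $3R_1L$ into $R_1$ windows of length $3L$, and let $v_1,\dots,v_{R_1}$ be their middle thirds. Then for every $\theta\in\T$,
$$|\widehat{q\nu_I}(\theta)|^2\le\rho+\frac4{R_1}\sum_{i=1}^{R_1}|\widehat{Q\lambda_{v_i}}(\theta)|^2.$$
\end{lemma}
\begin{proof}
We may assume that the left side is at least $\rho$. Since $|\sin\pi t|\ge2\|t\|$,
$$\rho\le\prod_{j\in I}\cos^2(\pi b^jq\theta)\le\exp\Bigl(-4\sum_{j\in I}\|b^jq\theta\|^2\Bigr).$$
Call $j\in I$ a \emph{jump} if $\|b^jq\theta\|\ge1/(2b^s)$. There are at most $b^{2s}\log(1/\rho)$ jumps. So at least half of the $R_1$ windows of length $3L$ contain no jump.

Let $\{m,\dots,m+3L-1\}$ be such a window, with middle third $v_i$. Let $j$ and $j'$ be the first and last elements of $I$ in it. Then $j<m+L$ and $j'+s\ge m+3L$. If $\|t\|<1/(2b^s)$, then $\|b^st\|=b^s\|t\|$. Applying this repeatedly gives
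$$\|b^jq\theta\|=b^{j-j'}\|b^{j'}q\theta\|\le\tfrac12b^{\,j-m-3L}.$$
Every $u$ in the support of $Q\lambda_{v_i}$ is $b^jq$ times an integer of absolute value at most $Qb^{m+2L-j}$. Hence $\|u\theta\|\le\frac12Qb^{-L}\le\frac18$. It follows that $|\widehat{Q\lambda_{v_i}}(\theta)|^2\ge\cos^2(\pi/4)=\frac12$. The second term on the right side is therefore at least $1$.
\end{proof}

\subsection{PET induction along the $\IP$}
We follow the induction of \cite{Le,HS}. We keep the shifts as formal variables, so that the degenerate ones need to be discarded only once, at the end.

\begin{dfn}
Consider polynomials in $y$ whose coefficients are integer polynomials in finitely many parameters. Degrees and leading coefficients refer to $y$. A tuple $(p_1,\dots,p_m)$ is \emph{standard} if all $p_j$ and all $p_j-p_{j'}$ with $j\ne j'$ have positive degree, and $p_1$ has the largest degree. Two polynomials are \emph{equivalent} if they have the same degree and leading coefficient. The \emph{weight} of the tuple lists the number of equivalence classes in each degree. Weights are ordered lexicographically, starting from the highest degree.
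\end{dfn}

\begin{prop}\label{pet}
There are $r\ge0$ and $s\ge2$, depending only on $k$ and $d$, with the following property. For each $0\le i\le k$ there are nonzero integer polynomials $q_1,\dots,q_s$ in the variables $\hh=(h_1,h_1',\dots,h_r,h_r')$, depending only on $k,d,i$, such that
$$|\Lambda_I(f_0,\dots,f_k)|^{2^{r+1}}\le\E_{h_1,h_1'\in\CC_{J_1}}\cdots\E_{h_r,h_r'\in\CC_{J_r}}\|f_i\|_{q_1(\hh)\nu_{I_1},\dots,q_s(\hh)\nu_{I_s}}$$
for all $1$-bounded $f_0,\dots,f_k$ and all partitions $I=J_1\cup\dots\cup J_r\cup I_1\cup\dots\cup I_s$.
\end{prop}
\begin{proof}
Fix $i$. For $a=0,1,\dots$ we construct an inequality
\begin{equation}\label{petstep}
|\Lambda_I(f_0,\dots,f_k)|^{2^a}\le\E_{\hh}\Bigl\|\E_{y\in\CC_{I'}}\prod_{j=1}^mT^{p_j(y)}g_j\Bigr\|_2,\qquad I'=I\setminus(J_1\cup\dots\cup J_a).
\end{equation}
Here $(p_1,\dots,p_m)$ is a standard tuple with parameters $h_1,h_1',\dots,h_a,h_a'$. The function $g_1$ is $f_i$. The other $g_j$ are $1$-bounded, and may depend on the parameters but not on $y$.

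For $a=0$, choose $i'\ne i$, translate $x$ by $-i'y^d$, and apply the Cauchy--Schwarz inequality. This gives \eqref{petstep} with the polynomials $(j-i')y^d$, $j\neq i'$, where we list $j=i$ first.

Suppose that \eqref{petstep} holds and $e=\deg p_1\ge2$. By \eqref{split}, the average over $\CC_{I'}$ is the average over $y+h$ with $h\in\CC_{J_{a+1}}$ and $y\in\CC_{I'\setminus J_{a+1}}$. Apply the Cauchy--Schwarz inequality in $\hh$ and $y$. The square of the right side of \eqref{petstep} is then at most
$$\E_\hh\E_{h,h'\in\CC_{J_{a+1}}}\E_{y\in\CC_{I'\setminus J_{a+1}}}\E_x\prod_{j=1}^mg_j(x+p_j(y+h))\,g_j(x+p_j(y+h')).$$
When $p_j$ is linear, we merge its two factors into one function evaluated at $x+p_j(y+h')$. Choose $p_{j_0}$ of minimal degree, and if possible not equivalent to $p_1$. Translate $x$ by $-p_{j_0}(y+h')$, and use the Cauchy--Schwarz inequality to remove the factor that no longer depends on $y$. We obtain \eqref{petstep} for $a+1$, with the polynomials
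$$p_j(y+h)-p_{j_0}(y+h')\quad(\deg p_j\ge2),\qquad p_j(y+h')-p_{j_0}(y+h')\quad(j\ne j_0).$$
The first of them is $p_1(y+h)-p_{j_0}(y+h')$, and it carries $f_i$.

We check that the new tuple is standard. For $j\ne j'$, the polynomial $p_j(y+h)-p_{j'}(y+h')$ has positive degree, because this is so when $h=h'$. If $\deg p_j\ge2$, then $p_j(y+h)-p_j(y+h')$ has degree $\deg p_j-1>0$. So all the new polynomials and their differences have positive degree. If $p_{j_0}$ is not equivalent to $p_1$, the first new polynomial has degree $e$, which is maximal. Otherwise all the $p_j$ are equivalent, and all new degrees are at most $e-1$. In the first new polynomial, the coefficient of $y^{e-1}$ is then a nonzero multiple of $h-h'$ plus terms free of $h$ and $h'$. So its degree is again maximal.

The number of classes is unchanged in each degree above $\deg p_{j_0}$, and it drops by one in degree $\deg p_{j_0}$. Hence the weight decreases, and the process ends with a linear tuple. The tuples depend only on $k$, $d$ and $i$. Let $r$ be the largest number of steps, and $s$ the largest value of $\max(m,2)$ at the final step, over all $i$.

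At the final step $p_j(y)=c_jy+c_j'$, where $c_0=0,c_1,\dots,c_m$ are distinct polynomials in the parameters. Let $g_0$ be the function inside the norm in \eqref{petstep}. It is $1$-bounded, and
$$\|g_0\|_2^2=\E_x\E_{y\in\CC_{I'}}\,g_0(x)\prod_{j=1}^mg_j(x+p_j(y)).$$
Write $y=y_0+z_1+\dots+z_s$ with $z_\kappa\in\CC_{I_\kappa}$, where $y_0$ comes from the unused sets $J_a$. Choose a surjection $\pi\colon\{1,\dots,s\}\to\{0,\dots,m\}\setminus\{1\}$, and translate $x$ by $-\sum_\kappa c_{\pi(\kappa)}z_\kappa$. The factor $g_{\pi(\kappa)}$ no longer depends on $z_\kappa$. The function $f_i$ is evaluated at $x+p_1(y_0)+\sum_\kappa q_\kappa z_\kappa$, where $q_\kappa=c_1-c_{\pi(\kappa)}$ is a nonzero polynomial. Applying Lemma~\ref{boxfacts}(i) for each $y_0$ gives $\|g_0\|_2^2\le\|f_i\|_{q_1\nu_{I_1},\dots,q_s\nu_{I_s}}$. Squaring \eqref{petstep} and using $|\Lambda_I|\le1$ finishes the proof.
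\end{proof}

\subsection{Reduction to a single window}

\begin{proof}[Proof of Theorem~\ref{control}]
Take $r$ and $s$ from Proposition~\ref{pet}, and put $\eta_1=\frac12\eta^{2^{r+1}}$. Let $\ell=r\ell_0$, with $\ell_0$ to be chosen. Split $[\ell]$ into sets $J_1,\dots,J_r$ of size $\ell_0$, and split $w$ into its residue classes $I_1,\dots,I_s$ modulo $s$.

The variables in $\hh$ are independent, and each is uniform on a set of size $2^{\ell_0}$. By the Schwartz--Zippel lemma, $q_1(\hh)\cdots q_s(\hh)$ vanishes with probability $O(2^{-\ell_0})$. This is at most $\eta_1$ for a suitable $\ell_0=O(\log(2/\eta))$. Proposition~\ref{pet} now gives nonzero integers $q_1,\dots,q_s$ such that
$$\|f_i\|^{2^s}_{q_1\nu_{I_1},\dots,q_s\nu_{I_s}}\ge\rho_0:=\eta_1^{2^s}.$$
They satisfy $|q_\kappa|\le H$, where $H=b^{O(1/\eta)}$ is an integer that depends only on $k,d,b,\eta$. Put
$$Q=H!,\qquad\rho=8^{-s}\rho_0,\qquad R_1=\lceil2b^{2s}\log(1/\rho)\rceil,\qquad R=(3R_1)^s.$$
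For large $C_1$, the stated bounds on $\ell$, $R$ and $Q$ hold, and so do $L\ge s$ and $b^L\ge4Q$.

We now replace the $s$ measures one at a time. Let $w_0=w$. We find windows $w_0\supseteq w_1\supseteq\dots\supseteq w_s$, with $w_a$ of length $(3R_1)^{s-a}L$, such that
$$V_a:=\|f_i\|^{2^s}_{Q\lambda_{w_1},\dots,Q\lambda_{w_a},\,q_{a+1}\nu_{I_{a+1}},\dots,q_s\nu_{I_s}}\ge8^{-a}\rho_0.$$
Suppose that $w_a$ has been found for some $a<s$. Apply Lemma~\ref{digitlemma} to $q_{a+1}\nu_{I_{a+1}}$ with $v=w_a$. Integrate the resulting inequality against the measure that Lemma~\ref{boxfacts}(iii) gives for position $a+1$. Since $V_a\ge2\rho$, one of the middle thirds $w_{a+1}$ satisfies $V_{a+1}\ge(V_a-\rho)/4\ge V_a/8$.

Finally, take $w'=w_s$. It is contained in every $w_a$. So replacing each $Q\lambda_{w_a}$ by $Q\lambda_{w'}$ does not decrease the seminorm, and $\|f_i\|_{w'}^{2^s}\ge8^{-s}\rho_0$. This is the claim, for large $C_1$.
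\end{proof}

\section{Polynomial recurrence along $\IP$ sets over tori}\label{sec:tori}

In this section we find integers $q$ that satisfy many Diophantine conditions, and whose nonzero digits are so far apart that $q\,\CC_D\subseteq\CC$. What matters is that the number of digits of $q$ is polynomial in $D$, with an exponent that does not depend on the number of conditions.

\subsection{The linear case}
The sunflower lemma of Erd\H os and Rado \cite{ER} states that a family of more than $t!(r-1)^t$ sets of size $t$ contains $r$ sets whose pairwise intersections all coincide. Its use for finding disjoint sets with equal sums goes back to Erd\H os and S\'ark\"ozy \cite{ES}.

\begin{lemma}\label{linear}
Let $B\ge2$ and $K,a\ge1$ be integers. Put
$$J=K(a+1),\qquad t=K(J+a+1),\qquad r=B(J+1),\qquad M=2t^2r.$$
For any $v_1,\dots,v_M\in\T^K$ there are $x_1,\dots,x_M\in\{0\}\cup\{1,B,\dots,B^J\}$, not all zero, such that $\|\sum_ix_iv_i\|\le2^{-a}$.
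\end{lemma}
\begin{proof}
Divide $\T^K$ into $2^t$ cubes of side $2^{-(J+a+1)}$. There are at least $(M/t)^t$ sets $S\subseteq\{1,\dots,M\}$ of size $t$. For at least $(M/2t)^t=(tr)^t$ of them, the sums $\sum_{i\in S}v_i$ lie in the same cube. Apply the sunflower lemma to these sets, and remove the common intersection. We obtain disjoint nonempty sets $S_1,\dots,S_r$ whose sums are all within $2^{-(J+a+1)}$ of $v=\sum_{i\in S_1}v_i$.

By Dirichlet's theorem there is $1\le m\le2^J$ with $\|mv\|\le2^{-a-1}$. The sum of the base $B$ digits of $m$ is at most $r$. So $m=B^{j_1}+\dots+B^{j_{r'}}$ with $r'\le r$ and $0\le j_\kappa\le J$. Put $x_i=B^{j_\kappa}$ if $i\in S_\kappa$ with $\kappa\le r'$, and $x_i=0$ otherwise. Then
$$\Bigl\|\sum_ix_iv_i-mv\Bigr\|\le m\,2^{-(J+a+1)}\le2^{-a-1}.\qedhere$$
\end{proof}

\subsection{Monomials of higher degree}
We use the usual scheme for polynomial recurrence along an $\IP$ (compare \cite{B96}). We first make the cross terms negligible by induction on the degree, and then treat the pure powers as a linear problem.

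\begin{thm}[Recurrence with sparse digits]\label{recurrence}
For every $e\ge0$ there is a positive integer $C(e)$, depending only on $e$, with the following property. Let $D\ge b$ be an integer. Let $\mathcal F$ be a set of at most $D$ pairs $(\theta,j)$ with $\theta\in\R$ and $1\le j\le e$. Then there is a positive integer $q$ such that
$$q\,\CC_D\subseteq\CC_{D^{C(e)}}\qquad\text{and}\qquad\|\theta q^j\|\le b^{-D}\quad\text{for all }(\theta,j)\in\mathcal F.$$
\end{thm}
\begin{proof}
For $e=0$ take $q=1$. Let $e\ge1$, and take $J$ and $M$ from Lemma~\ref{linear} with $B=b^e$, $K=D$ and $a=D^2+1$. Since $2\le b\le D$, we have $J,M\le D^{O_e(1)}$ and $2^{-a}\le\frac12b^{-D}$. Choose an integer $D'\le D^{O_e(1)}$ such that
$$D'\ge eDM^e,\qquad D'\ge D+J,\qquad M^eb^{eJ-D'}\le\tfrac12b^{-D},$$
and put $n'=(D')^{C(e-1)}$.

We choose positive integers $q_1,\dots,q_M$ in turn. We require that $q_i\,\CC_{D'}\subseteq b^{(i-1)n'}\CC_{n'}$, and that
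\begin{equation}\label{cross}
\|\theta\,\Pi\,q_i^{j'}\|\le b^{-D'}
\end{equation}
whenever $(\theta,j)\in\mathcal F$, $1\le j'\le\min(j,e-1)$, and $\Pi$ is a product of $j-j'$ factors from $q_1,\dots,q_{i-1}$, with repetitions allowed. There are at most $D'$ such conditions. The induction hypothesis, applied to the pairs $(\theta\,\Pi\,b^{(i-1)n'j'},j')$, provides $q_i/b^{(i-1)n'}$.

Let $v_i\in\T^D$ have coordinates $\theta q_i^e$ for $(\theta,e)\in\mathcal F$, padded with zeros. Lemma~\ref{linear} gives $y_i\in\{0\}\cup\{1,b,\dots,b^J\}$, not all zero, such that $\|\sum_iy_i^ev_i\|\le\frac12b^{-D}$. Put $q=\sum_iy_iq_i$.

Let $(\theta,j)\in\mathcal F$, and expand $\theta q^j$ into $M^j$ terms. If $j=e$, the pure powers $\theta(y_iq_i)^e$ together contribute at most $\frac12b^{-D}$ modulo $1$. In every other term, the largest index occurs at most $e-1$ times. By \eqref{cross}, such a term is within $b^{eJ-D'}$ of an integer. Hence $\|\theta q^j\|\le b^{-D}$.

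Finally, let $z\in\CC_D$. Then $y_iz\in\CC_{D'}$, and so $q_iy_iz\in b^{(i-1)n'}\CC_{n'}$. These numbers occupy disjoint ranges of digits. Therefore $qz\in\CC_{Mn'}$, and $Mn'\le D^{O_e(1)}$.
\end{proof}

\section{Nilsequences on progressions with sparse difference}\label{sec:nil}

Leng, Sah and Sawhney \cite{LSS2} divide an interval into progressions on which given nilsequences are almost constant, by working down the filtration. We follow their scheme, with Theorem~\ref{recurrence} in place of Schmidt's theorem on fractional parts. It is convenient to use a random progression rather than a partition.

\begin{prop}\label{nilconstant}
For every $t\ge1$ there is $C_2=C_2(t,d)$ with the following property. Let $D\ge\max(b,C_2)$, $1\le Q<b^D$ and $M\ge b^{D^{C_2}}$ be integers. Suppose that we are given at most $D$ nilsequences of degree $t$ and complexity at most $D$. Then there is a random progression
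$$P=\{u+(q^d/Q)v:v\in[b^{(d+1)D}]\}\subseteq[M],$$
where $q$ is a positive multiple of $Q$ with $q\,\CC_D\subseteq\CC_{D^{C_2}}$, such that:
\begin{enumerate}[label=(\roman*)]
\item $|\E_P\E_{n\in P}f(n)-\E_{n\in[M]}f(n)|\le1/D$ for every $1$-bounded $f$;
\item each of the nilsequences varies by at most $1/D$ on $P$, for every outcome $P$.
\end{enumerate}
\end{prop}
\begin{proof}
Throughout, $D$ is large in terms of $t$ and $d$. Put $S=t(t+1)/2$ and $D_S=D$. Define $D_{a-1}=D_a^{3C(dt)}$ for $a=S,\dots,0$, and put $M_a=b^{(d+1)D_a}$. We take $C_2$ so large that $D^{C_2}\ge(d+1)D_{-1}$. We construct nested random progressions $[M]\supseteq P_0\supseteq\dots\supseteq P_S$, where $P_a$ is parametrized by $v\in[M_a]$.

\emph{The refinement steps.} At step $a$ we choose at most $D^2$ pairs $(\theta,j)$ with $j\le dt$, depending on the outcome of the earlier steps. Theorem~\ref{recurrence}, with parameter $D_a^3$, gives $q_a$ such that
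\begin{equation}\label{qa}
q_a\,\CC_{D_a}\subseteq\CC_{D_{a-1}},\qquad\|\theta q_a^j\|\le b^{-D_a^3}.
\end{equation}
In particular $q_a<b^{D_{a-1}}$, and so $q_a^dM_a\le b^{-D}M_{a-1}$.

At step $0$ we use the single pair $(1/Q,1)$, which forces $Q\mid q_0$. We let $P_0=u_0+(q_0^d/Q)[M_0]$, with $u_0$ uniform in $[M-q_0^dM_0]$. At step $a\ge1$ we choose $v_0$ uniformly in $[M_{a-1}-q_a^dM_a]$. We obtain $P_a$ from $P_{a-1}$ by the substitution $v\mapsto v_0+q_a^dv$.

For each fixed $v\in[M_a]$, the point $v_0+q_a^dv$ is uniform on an interval that fills all but a proportion $b^{-D}$ of $[M_{a-1}]$. The same applies at step $0$. So each step changes the expected average of a $1$-bounded function by at most $2b^{-D}$, and (i) holds for $P=P_S$. By \eqref{qa}, the product $q=q_0\cdots q_S$ satisfies $q\,\CC_D\subseteq\CC_{D_{-1}}$. It remains to choose the pairs so that (ii) holds.

\emph{Real polynomials.} Suppose that we have at most $D^2$ real polynomials in $v$, of degree at most $j\le t$. At the next step use the pairs $(\theta,dj)$, where $\theta$ runs over their coefficients of $v^j$. After the substitution, these coefficients become $\theta q_a^{dj}$, whatever $v_0$ is. By \eqref{qa}, each leading term is then an integer multiple of $v^j$, plus a multiple of $v^j$ that is at most $M_a^tb^{-D_a^3}\le b^{-D}$ in absolute value on $[M_a]$. Set both parts aside, and repeat with the remainder, which has degree at most $j-1$.

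Later substitutions preserve integer coefficients and only shrink the range. So after $j$ steps, each of the original polynomials has the form $z(v)+\epsilon(v)$. Both parts have degree at most $j$, and $z$ has integer coefficients. On the current range, $\epsilon$ is within $jb^{-D}$ of a constant in $[0,1)$.

\emph{Descending the filtration.} Let $F(g(n)\Gamma)$ be one of the nilsequences; we treat them all at the same time. We show by induction on $j=1,\dots,t+1$ that, after step $j(j-1)/2$, the restriction of $g$ to the current progression has the form
$$\epsilon_1(v)\cdots\epsilon_{j-1}(v)\,g_j(v)\,\gamma(v).$$
Here $\gamma$ takes values in $\Gamma$, and $g_j$ is a polynomial sequence with values in $G_j$. Only the coordinates of level $i$ of $\epsilon_i(v)$ are nonzero, and each of them is within $tb^{-D}$ of a constant in $[0,1)$.

For $j=1$ take $g_1$ to be the restriction of $g$ to $P_0$. Given the factorization for some $j\le t$, consider the coordinates of level $j$ of $g_j$, for all the nilsequences. By (N2) they are at most $D^2$ polynomials of degree at most $j$. After $j$ more steps they split as $z(v)+\epsilon(v)$. Let $\gamma_j(v)$ and $\epsilon_j(v)$ have these two parts as their coordinates of level $j$, with all other coordinates zero. Both are polynomial sequences by (N2), and $\gamma_j$ takes values in $\Gamma$. By (N1) and (N3), $g_{j+1}=\epsilon_j^{-1}g_j\gamma_j^{-1}$ is a polynomial sequence with values in $G_{j+1}$. Replacing $\gamma$ by $\gamma_j\gamma$ completes the induction.

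On $P_S$ we therefore have $g\Gamma=\epsilon_1\cdots\epsilon_t\Gamma$. The coordinates of $\epsilon_1\cdots\epsilon_t$ are those of its factors, listed in order. They lie in $[-2,2]$ and vary by at most $2tb^{-D}$. By Lemma~\ref{lipschitz}, the nilsequence varies by at most $2t(2D)^{4t}b^{-D}\le1/D$.
\end{proof}

\section{Dense models on windows}\label{sec:models}

Let $s$ be as in Theorem~\ref{control}. In this section $A\subseteq X$ is a periodic $n$-free set, $D$ and $Q$ are positive integers, $0<\varepsilon\le1/2$, and
$$\beta=\min\bigl(1,\alpha(D)+b^{-D}\bigr).$$
We approximate $\one_A$ by a function that is bounded by $\beta$.

\begin{dfn}
The set of \emph{models} of $A$ on a window $w$ is
$$\KK_w=\{g\colon X\to[0,\beta]\ :\ \|\one_A-g\|_w\le\varepsilon\}.$$
\end{dfn}

This set is compact and convex. By \eqref{monotone}, $\KK_{w'}\subseteq\KK_w$ whenever $w'\subseteq w$.

\subsection{Existence of models}
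The minimax argument below is that of the dense model theorem \cite{Go10,RTTV}.

\begin{prop}\label{model}
There is $C_3$ with the following property. If $D\ge b^{\varepsilon^{-C_3}}$ and $Q<b^D$, then $\KK_w\ne\varnothing$ for every window $w\subseteq[n]$ of length at least $D^{C_3}$.
\end{prop}
\begin{proof}
Let $C_2=C_2(s-1,d)$. By shrinking $w$, we may assume that it has length exactly $D^{C_2}$ and that its first element $m$ is divisible by $d$. Put
$$M=b^{D^{C_2}},\qquad\kappa=Qb^m,\qquad\varepsilon'=\frac{\varepsilon^{2^s}}{(s+1)2^{s^2}}.$$
Let $\Omega$ be given by Theorem~\ref{inverse} for $\varepsilon'$. For large $C_3$ we have $D\ge\max(b,C_2,17\Omega^2)$. For $x\in X$ define $f_x(u)=\one_A(x+\kappa u)$.

\emph{Step 1: progressions.} Let $P$ be any progression of the form in Proposition~\ref{nilconstant}. The restriction of $f_x$ to $P$ is $v\mapsto\one_A(x'+\tilde q^{\,d}v)$ for some $x'$, where $\tilde q=b^{m/d}q$. We have $\tilde q\,\CC_D\subseteq\CC_{m+D^{C_2}}\subseteq\CC_n$. So the set $\{v\in\Z:x'+\tilde q^{\,d}v\in A\}$ is $D$-free. Since $P$ has $b^{(d+1)D}$ terms, Lemma~\ref{interval} gives
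\begin{equation}\label{upper}
\E_{u\in P}f_x(u)\le\beta.
\end{equation}

\emph{Step 2: local models.} We claim that for each $x$ there is $g_x\colon[M]\to[0,\beta]$ with $\|f_x-g_x\|_{U^s[M]}\le\varepsilon'$. Suppose that this fails for some $x$. Write $\langle\cdot,\cdot\rangle$ for the normalized inner product on $[M]$. By Theorem~\ref{inverse}, for each $g\colon[M]\to[0,\beta]$ there is a nilsequence $\phi$ of degree $s-1$ and complexity at most $\Omega$ with $\langle f_x-g,\phi\rangle\ge1/\Omega$. By the minimax theorem, there is a convex combination $\Psi_0$ of such nilsequences with $\langle f_x-g,\Psi_0\rangle\ge1/(2\Omega)$ for all these $g$.

Sample $K=\lceil16\Omega^2\rceil\le D$ terms of $\Psi_0$ independently. Their average $\Psi$ satisfies $\E\|\Psi-\Psi_0\|_2^2\le1/K$. So for some choice of the sample, $\langle f_x-g,\Psi\rangle\ge1/(4\Omega)$ for all $g$. Take $g=\beta\one_{\{\Psi>0\}}$, and put $\Psi_+=\max(\Psi,0)$. Since $f_x\ge0$, we get
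$$\langle f_x-\beta,\Psi_+\rangle\ge\frac1{4\Omega}.$$
Now apply Proposition~\ref{nilconstant} to the $K$ nilsequences. On each outcome $P$, the function $\Psi_+$ is within $1/D$ of a nonnegative constant. By \eqref{upper}, $\E_{u\in P}(f_x(u)-\beta)\Psi_+(u)\le1/D$. Property (i) then gives $\langle f_x-\beta,\Psi_+\rangle\le2/D<1/(4\Omega)$, which is a contradiction.

\emph{Step 3: gluing.} Define $g(x)=\E_{u\in[M]}g_{x-\kappa u}(u)$, which takes values in $[0,\beta]$. Put $F=\one_A-g$ and $F_x=(f_x-g_x)\one_{[M]}$. Then $F(x)=\E_{u\in[M]}F_{x-\kappa u}(u)$. Insert this at the vertex $\omega=0$ in the definition of the seminorm, and translate $x$:
$$\|F\|_w^{2^s}=\E_x\E_{h,h'\in[M]^s}\frac1M\sum_{u\in\Z}F_x(u)\prod_{\omega\ne0}F\Bigl(x+\kappa u+\kappa\sum_j\omega_j(h_j'-h_j)\Bigr).$$
Substitute $u=v+h_1+\dots+h_s$. Only the values $-sM<v<M$ contribute. The factor indexed by $\omega$ no longer depends on $h_j$ if $\omega_j=1$. So for fixed $x,h',v$, the average over $h$ has the form
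$$\E_{h\in[M]^s}F_x(v+h_1+\dots+h_s)\prod_ju_j(h),$$
where $u_j$ is $1$-bounded and does not depend on $h_j$.

Regard this as an average over $(\Z/2^sM\Z)^s$, at the cost of a factor $2^{s^2}$. There is no wraparound, because $2^s\ge s+1$. Since $s\ge2$, each cutoff $\one_{[M]}(h_j)$ can be absorbed into a function $u_{j'}$ with $j'\ne j$. By \eqref{box}, the average is at most $2^{s^2}\|F_x\|_{U^s[M]}\le2^{s^2}\varepsilon'$ in absolute value. Summing over $v$ gives $\|F\|_w^{2^s}\le(s+1)2^{s^2}\varepsilon'=\varepsilon^{2^s}$. Hence $g\in\KK_w$.
\end{proof}

\subsection{Stable windows}
Theorem~\ref{control} does not tell us in advance which subwindow it will select. So we need a single model that works on all of them. We find it by an energy increment over scales, in the spirit of \cite{Tao}. The energy is the least norm of a model.

\begin{prop}\label{stable}
Let $R,L\ge1$ be integers and let $J=\lceil\varepsilon^{-2^{s+1}}\rceil+1$. Let $w_0$ be a window of length $R^JL$, and suppose that $\KK_w\ne\varnothing$ for all windows $w\subseteq w_0$ of length at least $L$. Then there are an integer $L'\ge L$, a window $w\subseteq w_0$ of length $RL'$, and a function $g\in\KK_w$, such that
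$$\|\one_A-g\|_{w'}\le2\varepsilon\qquad\text{for every window }w'\subseteq w\text{ of length }L'.$$
\end{prop}
\begin{proof}
Let $g_w$ be the element of $\KK_w$ of least $L^2$ norm. If $w'\subseteq w$, then $g_{w'}\in\KK_w$. Convexity gives $\langle g_{w'}-g_w,g_w\rangle\ge0$, and so
$$\|g_{w'}-g_w\|_2^2\le\|g_{w'}\|_2^2-\|g_w\|_2^2.$$
Start with $w=w_0$. If some window $w'\subseteq w$ of length $|w|/R$ satisfies $\|g_{w'}-g_w\|_2>\varepsilon^{2^s}$, replace $w$ by $w'$ and repeat. Each replacement raises $\|g_w\|_2^2\in[0,1]$ by more than $\varepsilon^{2^{s+1}}$. So we stop at a window $w$ of length $R^jL$ with $j\ge1$. For every $w'\subseteq w$ of length $L'=R^{j-1}L$, Lemma~\ref{boxfacts}(ii) gives
$$\|\one_A-g_w\|_{w'}\le\|\one_A-g_{w'}\|_{w'}+\|g_{w'}-g_w\|_2^{1/2^s}\le2\varepsilon.\qedhere$$
\end{proof}

\section{Applications}

\subsection{The density increment}
We state the increment as a recursion for $\alpha$. A polynomial increase in the number of digits lowers the extremal density by a constant factor.

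\begin{prop}\label{increment}
Let $c_0=1/(8k+8)$. There is $C_4$ such that, for $0<\delta\le1/2$ and every integer $D\ge b^{\delta^{-C_4}}$,
$$\alpha(D^{C_4})\le\max\bigl(\delta,(1-c_0)\alpha(D)\bigr).$$
\end{prop}
\begin{proof}
We may assume that $\alpha(D)\ge\delta$. Put $\eta=c_0\delta^{k+1}$, and take $\ell,Q,R$ from Theorem~\ref{control}. Put
$$\varepsilon=\eta^{C_1}/3,\qquad L=D^{C_3},\qquad n=D^{C_4},$$
and let $J$ be as in Proposition~\ref{stable}. Then $1/\varepsilon$ and $J$ are at most $\delta^{-O(1)}$. So for large $C_4$ we have
$$\ell,\ \ R^J,\ \ \log_2(4Q),\ \ b^{C_1/\eta},\ \ b^{\varepsilon^{-C_3}}\ \le\ D,\qquad 2^{-D}<\eta,\qquad\ell+R^JL\le n.$$

Suppose that $A\subseteq X$ is a periodic $n$-free set of density greater than $(1-c_0)\alpha(D)$. Let $w_0=\{\ell,\dots,\ell+R^JL-1\}$. By Proposition~\ref{model}, we may apply Proposition~\ref{stable} to $w_0$. Let $L'$, $w$ and $g$ be as given there, and put $I=[\ell]\cup w\subseteq[n]$.

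Every window $w'\subseteq w$ of length $L'$ satisfies $\|\one_A-g\|_{w'}\le2\varepsilon<\eta^{C_1}$. By Theorem~\ref{control}, $|\Lambda_I(f_0,\dots,f_k)|<\eta$ whenever the $f_i$ are $1$-bounded and one of them is $\one_A-g$. Replacing the functions one at a time, we get
\begin{equation}\label{compare}
|\Lambda_I(\one_A)-\Lambda_I(g)|\le(k+1)\eta=\delta^{k+1}/8.
\end{equation}

We now count progressions in the model. We have $\beta\ge\delta$ and $\alpha(D)\ge\beta-b^{-D}$. Both $\varepsilon$ and $b^{-D}$ are at most $\eta\le c_0\beta$. By Lemma~\ref{boxfacts}(ii),
$$\E g\ge(1-c_0)\alpha(D)-\varepsilon\ge(1-3c_0)\beta.$$
Apply the inequality $\prod_i(1-t_i)\ge1-\sum_it_i$ to the numbers $t_i=1-g(x+iy^d)/\beta\in[0,1]$, and average. This gives
$$\Lambda_I(g)\ge\beta^{k+1}\bigl(1-3c_0(k+1)\bigr)\ge\tfrac58\delta^{k+1}.$$
By \eqref{compare}, $\Lambda_I(\one_A)\ge\delta^{k+1}/2$.

On the other hand, $A$ is $n$-free, so only $y=0$ contributes to $\Lambda_I(\one_A)$. Hence $\Lambda_I(\one_A)\le2^{-|I|}\le2^{-D}<\eta$. This is a contradiction.
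\end{proof}

\subsection{Progressions with restricted digits}
We can now prove Theorem~\ref{main}, in the following slightly more precise form.

\begin{thm*}
There is $C_5$ such that for every $0<\delta\le1/2$ there is a positive integer $n\le b^{\delta^{-C_5}}$ with the following property. If $N\ge b^{dn}$, then no subset of $\{1,\dots,N\}$ with at least $\delta N$ elements is $n$-free.
\end{thm*}
\begin{proof}
Put $\delta'=\delta/4$, $D_0=\lceil b^{(\delta')^{-C_4}}\rceil$ and $D_{j+1}=D_j^{C_4}$. By Proposition~\ref{increment} and induction,
$$\alpha(D_j)\le\max\bigl(\delta',(1-c_0)^j\bigr).$$
Take $j=\lceil c_0^{-1}\log(1/\delta')\rceil$ and $n=D_j$. Then $\alpha(n)\le\delta/4$, and
$$\log_bn=C_4^{\,j}\log_bD_0\le\delta^{-O(1)}.$$
By Lemma~\ref{interval}, an $n$-free subset of $\{1,\dots,N\}$ has at most $2\alpha(n)N\le\delta N/2$ elements.
\end{proof}

Theorem~\ref{main} follows, since $dn\le b^{\delta^{-C}}$ for large $C$.

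\begin{proof}[Proof of Corollary~\ref{digitsets}]
Choose a nonzero digit $a\in\mathcal D$, and put $k'=2a^d\max_i|a_i|$. By Theorem~\ref{main}, for suitable $c$ and $C$ the set $A$ contains a progression of $k'+1$ terms with difference $z^d$, where $z\in\CC\setminus\{0\}$. Let $x$ be its middle term, and let $y=az$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dynamical}]
Take $n_1\le b^{(\delta/2)^{-C_5}}$ from the theorem above, applied with $\delta/2$, and put $N=b^{dn_1}$. The points $x\in Y$ for which $\{1\le u\le N:T^ux\in A\}$ has at least $\delta N/2$ elements form a set of measure at least $\delta/2$. For each such $x$ there are $1\le u\le N$ and $y\in\CC_{n_1}\setminus\{0\}$ such that $T^{u+iy^d}x\in A$ for $0\le i\le k$. There are at most $2^{n_1}N$ pairs $(u,y)$, and $T$ preserves $\mu$. So some $y$ satisfies
$$\mu\bigl(A\cap T^{-y^d}A\cap\dots\cap T^{-ky^d}A\bigr)\ge\frac{\delta}{2^{n_1+1}b^{dn_1}}.$$
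For large $C$, the number $n=b^{\delta^{-C}}$ is at least $n_1$, and the right side is at least $b^{-n}$.
\end{proof}

\end{document}
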